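\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Hy}{\mathbb H}
\newcommand{\St}{\mathcal S}
\newcommand{\Co}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\loc}{\mathrm{loc}}

\title{Einstein--Vlasov spacetimes as limits of dust}
\author{Claude}
\date{Autonomous unpublished manuscript}

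\begin{document}

\begin{abstract}
We determine, up to borderline cases, which smooth spacetimes are $C^1$ limits of classical solutions of the Einstein--dust equations. It is necessary that the stress-energy tensor be positive semidefinite with nonpositive trace, and it is sufficient that both inequalities be strict. The approximating metrics are of class $C^{2,\alpha}$ and are defined on the whole spacetime. No symmetry, smallness or gauge condition is assumed. Moreover every smooth solution of the massive Einstein--Vlasov system with locally bounded velocities is, together with its distribution function, a limit of single-stream dust solutions which conserve the rest mass. These are classical except on the boundary of the vacuum region. We also show that the flow lines of a classical dust solution need not be geodesics. The proof is a convex integration scheme in which the unknown is the metric.
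\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Einstein--dust equations
\begin{equation}\label{dust}
\left\{\begin{array}{l}
T(g)=\rho\, u\otimes u\\[4pt]
g(u,u)=-1
\end{array}\right.
\end{equation}
on a $4$-manifold $M$. Here $g$ is a metric of signature $(-,+,+,+)$, $\rho\geq 0$ is the density, $u$ is the future directed velocity, and
\[
T(g)^{\mu\nu}:=\mathrm{Ric}(g)^{\mu\nu}-\tfrac12 R(g)g^{\mu\nu}+\Lambda g^{\mu\nu}
\]
for a fixed cosmological constant $\Lambda\in\R$. We call $(g,\rho,u)$ a \emph{classical solution} if $g$ is $C^2$, $\rho$ and $u$ are continuous, and \eqref{dust} holds at every point. If $\rho>0$ and $u$ are $C^1$, the Bianchi identity implies that the integral curves of $u$ are geodesics and that the rest mass is conserved, namely
\begin{equation}\label{mass}
\dv_g(\rho u)=0 .
\end{equation}

We ask which spacetimes are limits of solutions of \eqref{dust} whose matter varies on smaller and smaller scales. This is a form of the averaging problem of relativistic cosmology, raised by Ellis \cite{El} and reviewed in \cite{CELU,Wi}. Fluctuations of the velocity are expected to act on large scales as an effective pressure \cite{BNSZ}, but the averaged equations of \cite{Bu} do not form a closed system (see \cite{BMR}). For the vacuum equations Burnett \cite{Bur} conjectured that the high-frequency limits are exactly the solutions of the massless Einstein--Vlasov system. We refer to \cite{HL1} for a survey of that problem, to \cite{GW} for general restrictions on high-frequency limits with matter, and to \cite{LL} for weakly regular fluid spacetimes with torus symmetry. To our knowledge the limits of dust spacetimes have not been characterized.

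Throughout, a \emph{spacetime} $(M,\bar g)$ comes with a global orthonormal frame $e_0,\dots,e_3$, with $e_0$ future timelike. Such a frame exists on every orientable globally hyperbolic $4$-manifold, since orientable $3$-manifolds are parallelizable. We identify tensors with their components in this frame, denote by $\nabla$ the derivatives of the components along the frame, and write $|F|_n:=\sum_{i\le n}|\nabla^iF|$. Thus $|F|_n$ is a function on $M$. We also fix
\[
\alpha:=\tfrac1{500}.
\]
Our first result says that the limits obey no equation at all, but only two inequalities.

\begin{theorem}\label{t:closure}
Let $(M,\bar g)$ be a smooth spacetime.
\begin{itemize}
\item[(a)] If $\bar g$ is a limit in $C^1_\loc$ of classical solutions of \eqref{dust}, then $T(\bar g)$ is positive semidefinite and $\tr_{\bar g}T(\bar g)\le 0$.
\item[(b)] Assume that $T(\bar g)$ is positive definite and $\tr_{\bar g}T(\bar g)<0$ everywhere. Then for every continuous $\omega:M\to(0,\infty)$ there is a classical solution of \eqref{dust} on $M$ with
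\begin{equation}\label{reg}
g\in C^{2,\alpha}_\loc,\qquad \rho,u\in C^\alpha_\loc,\qquad \rho>0,
\end{equation}
and $|g-\bar g|_1\le\omega$. Moreover $\rho$, $\rho^{-1}$ and $|u|$ are bounded by a continuous function which does not depend on $\omega$.
\end{itemize}
\end{theorem}

For instance, a Friedmann universe whose pressure is $w$ times its (positive) energy density is a limit of dust universes if $0<w<\frac13$, and it is not if $w<0$ or $w>\frac13$.

The second result contains the analogue for dust of the reverse Burnett conjecture. Let $\Hy\subset\R^4$ be the future unit hyperboloid, with its volume $dv$. By a \emph{distribution function} we mean a continuous $f:M\times\Hy\to[0,\infty)$ whose support is compact over each compact subset of $M$. Consider the equations
\begin{equation}\label{kinetic}
T(\bar g)=\int_\Hy v\otimes v\,f\,dv,\qquad \dv_{\bar g}\bar N=0,\qquad\text{where }\ \bar N:=\int_\Hy v\,f\,dv .
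\end{equation}
They hold for the solutions of the Einstein--Vlasov system, and also for those of the Einstein--Boltzmann system.

\begin{theorem}\label{t:vlasov}
Let $(M,\bar g)$ be a $C^2$ spacetime and $f$ a distribution function which satisfy \eqref{kinetic} in the sense of distributions. Assume that $\bar g$ and $\bar N$ are smooth in $\Omega:=\{x: f(x,\cdot)\not\equiv0\}$. Then there is a sequence $(g_n,\rho_n,u_n)$ such that
\begin{itemize}
\item[(a)] in $\Omega$ it is a classical solution of \eqref{dust} satisfying \eqref{reg}, and outside $\Omega$ we have $g_n=\bar g$ and $\rho_n=0$;
\item[(b)] $g_n\in C^1(M)$, $\rho_n|u_n|^2\in L^1_\loc(M)$, and both \eqref{dust} and \eqref{mass} hold on $M$ in the sense of distributions;
\item[(c)] $g_n\to\bar g$ in $C^1_\loc(M)$ and, for every $\varphi\in C_c(M\times\R^4)$,
\begin{equation}\label{conv}
\int_M\rho_n\,\varphi(x,u_n)\,dx\longrightarrow\int_M\int_\Hy\varphi f\,dv\,dx ,
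\end{equation}
where $dx$ is the volume of $\bar g$.
\end{itemize}
\end{theorem}

If there is no vacuum, the approximating solutions are classical everywhere. Otherwise we do not claim that $\rho_n$ is bounded near $\partial\Omega$. Applied to an isotropic static star of collisionless matter with finite radius \cite{RR}, the theorem gives bodies of dust which never collapse and whose exterior is exactly Schwarzschild.

Vlasov matter is a superposition of streams of dust which pass through each other, and this is how Huneau and Luk approximate massless Vlasov fields by many null dusts \cite{HL2}. In Theorem \ref{t:vlasov} there is only one stream, and its velocity is continuous in $\Omega$. For the opposite approximation, of dust by Vlasov matter, see \cite{AR}.

Since $f$ is not required to solve the Vlasov equation, we also find that the usual derivation of geodesic motion from the field equations needs more regularity than the equations themselves.

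\begin{corollary}\label{c:geodesic}
Let $\Lambda>0$. There is a classical solution of \eqref{dust} on $\R\times S^3$, satisfying \eqref{mass} and \eqref{reg}, for which some integral curve of $u$ is not a geodesic.
\end{corollary}

We have not tried to optimize $\alpha$. In Appendix \ref{s:rigid} we check that Theorem \ref{t:vlasov} is false with any exponent larger than $\frac13$. We do not decide the borderline cases of Theorem \ref{t:closure}, nor whether Einstein--Vlasov spacetimes are limits of \emph{smooth} dust solutions.

The proofs use the iteration of Nash \cite{Na}, which De Lellis and Sz\'ekelyhidi brought to the construction of continuous Euler flows \cite{DLS}; for compressible Newtonian fluids see \cite{GK,MQ}. Our building blocks are a relativistic version of the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}, whose $h$-principle for the incompressible Euler equations is the model for Theorem \ref{t:closure}. Likewise \eqref{conv} is modelled on the generation of measure-valued solutions in \cite{SW}. The idea of freezing the Mikado flows on small cells, and of translating them so that neighbouring ones do not meet, is due to De Lellis and Kwon \cite{DK}. We reach the dust states through a sequence of nearby sets of states, as in the in-approximations of Gromov \cite{Gr}.

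Three features are particular to our scheme. First, we perturb the metric and read the matter off its Einstein tensor. The oscillations have spacelike frequencies, for which the linearized Einstein equations reduce to a Poisson equation, so we never solve a constraint or an evolution problem. Second, we localize a tube by shrinking its cross section instead of its amplitude. All the averages are then linear in the cutoffs, and matching the stress-energy tensor and the mass current becomes a linear moment problem. Third, all the parameters are functions on $M$, which makes the construction global.

\section{Proofs of Theorems \ref{t:closure} and \ref{t:vlasov}}

A \emph{state} is a pair $s=(T,N)$ in the $14$-dimensional space $\St:=\mathrm{Sym}^2\R^4\times\R^4$. We set
\[
m(v):=(v\otimes v,v),\qquad \Co:=\text{the convex cone generated by } m(\Hy).
\]
Note that $\dv_gN=0$ if and only if the $3$-form $\iota_N\vol_g$ is closed. Both theorems follow from the next statement, whose proof takes up Sections \ref{s:moments}--\ref{s:scheme}.

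\begin{theorem}\label{t:general}
Let $(M,\bar g)$ be a smooth spacetime and $\bar N$ a smooth vector field such that $\bar s:=(T(\bar g),\bar N)\in\inte\Co$ at every point. Set $\bar J:=\iota_{\bar N}\vol_{\bar g}$. Then for every continuous $\omega>0$ there are a classical solution of \eqref{dust} satisfying \eqref{reg} and a $2$-form $H$ of class $C^1$ such that
\begin{equation}\label{general}
\iota_{\rho u}\vol_g=\bar J+dH,\qquad |g-\bar g|_1+|H|\le\omega .
\end{equation}
The functions $\rho$, $\rho^{-1}$, $|u|$ have a continuous bound independent of $\omega$.

Assume in addition that $\bar s=\int m(v)f\,dv$ for a distribution function $f$, and let $\sigma>0$ and $\varphi_1,\dots,\varphi_n\in C^1_c(M\times\R^4)$ be given. Then, with a bound which now depends on these data, we can also require
\begin{equation}\label{tests}
\Big|\int_M\rho\,\varphi_i(x,u)\,dx-\int_M\int_\Hy\varphi_if\,dv\,dx\Big|\le\sigma,\qquad i=1,\dots,n .
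\end{equation}
\end{theorem}

Recall that in local coordinates
\begin{equation}\label{divform}
T(g)=\partial_\mu\big(\mathcal A^\mu(g,\partial g)\big)+\mathcal B(g,\partial g)
\end{equation}
with smooth $\mathcal A^\mu$ and $\mathcal B$. This defines $T(g)$ as a distribution for $C^1$ metrics, continuously under $C^1_\loc$ convergence.

\begin{proof}[Proof of Theorem \ref{t:closure}]
(a) By \eqref{divform} the positive semidefinite tensors $T(g_n)$ converge to $T(\bar g)$ as distributions. The trace has the same structure \eqref{divform}, so $\tr_{g_n}T(g_n)=-\rho_n$ converges to $\tr_{\bar g}T(\bar g)$.

(b) Let $T$ be positive definite with negative trace. It is diagonal in some orthonormal basis $E_0,\dots,E_3$ with $E_0$ future timelike, say $T=\sum_\mu P_\mu E_\mu\otimes E_\mu$, where $P_\mu>0$ and $P_0>P_1+P_2+P_3$. Hence $T$ is the average of $W\otimes W$ over the eight future timelike vectors
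\[
W=\sqrt{P_0}\,E_0\pm\sqrt{P_1}\,E_1\pm\sqrt{P_2}\,E_2\pm\sqrt{P_3}\,E_3 .
\]
The set of such $T$ is open, so it lies in the interior of the projection of $\Co$ to $\mathrm{Sym}^2\R^4$. Since $\Co$ is convex with nonempty interior (see \eqref{stereo}), this is the projection of $\inte\Co$ \cite[Theorem 6.6]{Ro}. Thus near each point of $M$ there is a field $N$ with constant components and $(T(\bar g),N)\in\inte\Co$. A partition of unity and convexity give a global $\bar N$, and Theorem \ref{t:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vlasov}]
We may take the frame $C^2$ on $M$ and smooth in $\Omega$. At each $x\in\Omega$ the state $\bar s=\int m(v)f\,dv$ lies in $\inte\Co$. Otherwise a nonzero linear functional, nonnegative on $\Co$, would vanish at $\bar s$. It would then vanish on $m(v)$ for $v$ in an open subset of $\Hy$, which \eqref{stereo} excludes.

Let $r$ be the minimum of $1$ and the distance to $M\setminus\Omega$ in some smooth Riemannian metric. Choose a sequence $\varphi_i\in C^1_c(\Omega\times\R^4)$ which determines the weak convergence of nonnegative Radon measures on $\Omega\times\R^4$. Apply Theorem \ref{t:general} on $\Omega$ with $\omega=r^2/(10n)$, $\sigma=1/n$ and $\varphi_1,\dots,\varphi_n$. Outside $\Omega$ put $g_n=\bar g$, $\rho_n=0$, $u_n=e_0$ and $H_n=0$. Then (a) holds, $H_n$ is continuous, $g_n\in C^1(M)$ and $g_n\to\bar g$ in $C^1_\loc$.

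We now work in a small chart in which $1\le C|u_n|\le C^2u_n^0$, with $C$ independent of $n$. By \eqref{divform},
\begin{equation}\label{Y}
T(g_n)-T(\bar g)=\partial_\mu Y_n^\mu+Y_n,\qquad |Y_n^\mu|+|Y_n|\le Cr^2/n .
\end{equation}
The Lipschitz functions $\xi_\tau:=\min\{1,(r/\tau-1)_+\}$ increase to the indicator of $\Omega$ as $\tau\downarrow0$. Their gradients are $O(\tau^{-1})$ and vanish where $r>2\tau$. Testing \eqref{Y} with $\psi\xi_\tau$, where $0\le\psi\in C_c^\infty$, gives
\[
\int\psi\xi_\tau\big(\rho_nu_n\otimes u_n-T(\bar g)\big)=\int\xi_\tau\big(\psi Y_n-\partial_\mu\psi\,Y_n^\mu\big)+O(\tau).
\]
Monotone convergence in the $00$ component shows that $\rho_n|u_n|^2\in L^1_\loc$. We can then let $\tau\to0$ in all the components. Since $T(\bar g)$, $Y_n$ and $Y^\mu_n$ vanish outside $\Omega$, we obtain $T(g_n)=\rho_nu_n\otimes u_n$ as distributions on $M$. The same cutoff extends the identity in \eqref{general} to $M$, and $d\bar J=0$ gives \eqref{mass}. This proves (b).

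By construction \eqref{conv} holds for test functions supported over $\Omega$, in particular for $\xi_\tau\varphi$. The remainder is controlled by \eqref{Y}, since
\[
\limsup_{n\to\infty}\int\psi(1-\xi_\tau)\rho_n\le C\int\psi(1-\xi_\tau)\,T(\bar g)^{00}\longrightarrow0\qquad\text{as }\tau\to0 .
\]
Hence \eqref{conv} holds for every $\varphi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:geodesic}]
Choose $F_0,F_1\in C_c((1,\infty))$ with $|F_1|\le F_0$, $F_1\not\equiv0$ and $\int_\Hy(v^0)^iF_1(v^0)\,dv=0$ for $i=0,1,2$. Set
\begin{equation}\label{example}
f:=F_0(v^0)+\sin t\;F_1(v^0).
\end{equation}
Then $\bar N$ is a constant multiple of $\partial_t$, and $\int v\otimes v f\,dv=\mathrm{diag}(P_0,P,P,P)$ is constant. After multiplying $f$ by a constant we have $P_0+3P=2\Lambda$. Hence \eqref{kinetic} holds for the product metric $\bar g$ on $\R\times S^3$, where the sphere has curvature $(P_0+P)/2$. Let $(g_n,\rho_n,u_n)$ be given by Theorem \ref{t:vlasov}, and let $\mu_{n,t}$ be the measure induced by $\iota_{\rho_nu_n}\vol_{g_n}$ on $\{t\}\times S^3$. Its mass is independent of $t$, and it is bounded in $n$ by \eqref{Y}.

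Pick $\phi\in C^1_c(\R)$ with $\int\phi(v^0)v^0F_1\,dv\ne0$. By \eqref{conv}, the functions $I_n(t):=\int\phi(u_n^0)\,d\mu_{n,t}$ converge in $\mathcal D'(0,1)$ to a nonconstant function.

The superposition principle \cite[Theorem 8.2.1]{AGS} states that a weakly continuous curve of finite nonnegative measures, solving the continuity equation for a bounded field, is the curve of time marginals of a measure concentrated on the integral curves of the field. By \eqref{mass} it applies to $\mu_{n,t}$. Along a timelike geodesic of $g_n$ we have $\frac{d}{dt}\log u^0=o(1)$, uniformly for $t\in[0,1]$, because $dt$ is parallel for $\bar g$ and $g_n\to\bar g$ in $C^1_\loc$. If all the integral curves of all the $u_n$ were geodesics, we would get $\sup_{[0,1]}|I_n-I_n(0)|\to0$, a contradiction.
\end{proof}

\section{Moment problems on the hyperboloid}\label{s:moments}

In this section $\R^4$ carries the Minkowski metric $\eta$, unless another metric is indicated. We use twice the following elementary fact.

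\begin{itemize}
\item[$(*)$] Let $s_1,\dots,s_n$ span $\R^{14}$ and let $s=\sum c_is_i$. If $|s'-s|+\sum|s'_i-s_i|\le\xi$ with $\xi$ small, then $s'=\sum c_i's_i'$ with $|c_i'-c_i|\le C\xi$. The constants depend only on the $s_i$ and on a bound for the $c_i$.
\end{itemize}

We parametrize $\Hy$ by the unit ball of $\R^3$:
\[
v(z):=\frac{(1+|z|^2,\,2z)}{1-|z|^2}=\Big(\cosh t,\ \sinh t\,\frac z{|z|}\Big),\qquad \tanh\frac t2=|z| .
\]
Define the linear map $\mathsf M=(\mathsf M_0,\dots,\mathsf M_4)$ on $\St$ by
\[
\mathsf M(T,N):=\tfrac14\big(T^{00}-\tr T+2N^0,\ \ T^{0a}+N^a,\ \ T^{ab},\ \ T^{0a}-N^a,\ \ T^{00}-\tr T-2N^0\big),
\]
where $a,b\in\{1,2,3\}$. A direct computation gives
\begin{equation}\label{stereo}
\mathsf M\big(m(v(z))\big)=\frac{\mathsf P(z)}{(1-|z|^2)^2},\qquad \mathsf P(z):=\big(1,\ z,\ z\otimes z,\ |z|^2z,\ |z|^4\big).
\end{equation}
The components of $\mathsf P$ are the $14$ linearly independent polynomials familiar from moment closures in kinetic theory \cite{Le}. Hence $\mathsf M$ is an isomorphism, and the image under $m$ of any nonempty open subset of $\Hy$ spans $\St$.

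\subsection{Interior states}
We call $v(z)$ \emph{rational} if $z\in\Q^3\setminus\{0\}$.

\begin{lemma}\label{l:large}
Let $\mathcal K\subset\inte\Co$ be compact. There are a finite set $V$ of rational velocities and $c>0$ such that $m(V)$ spans $\St$ and every $s\in\mathcal K$ can be written as
\[
s=\sum_{v\in V}c_v\,m(v),\qquad c\le c_v\le c^{-1}.
\]
Given $\sigma'>0$ and a compact $K\subset\Hy$, we can choose $V$ and $c$ with the following further property. Whenever $s=\int m\,d\mu\in\mathcal K$ for a nonnegative measure $\mu$ on $K$, the coefficients can be taken so that
\begin{equation}\label{atomic}
\Big|\sum_vc_v\phi(v)-\int\phi\,d\mu\Big|\le\sigma'\|\phi\|_{C^1}\qquad\text{for all }\phi\in C^1_c(\R^4).
\end{equation}
\end{lemma}

\begin{proof}
The convex cone generated by the $m(v)$ with $v$ rational is dense in $\Co$, so it has the same interior. Each point of $\mathcal K$ is therefore interior to a simplex with vertices in that cone. By compactness, $\mathcal K$ lies in the interior of the cone generated by $m(V)$ for a finite $V$. For small $c$ the state $s-c\sum_Vm(v)$ is still in this cone, which gives the lower bound. The upper bound follows from $\sum c_v=-\tr T$. The argument also applies to any larger finite set.

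For the second claim let $\mathcal K'\subset\inte\Co$ be a compact neighbourhood of $\mathcal K$ and let $\tau\in(0,1)$. The masses of the measures $\mu$ are bounded. Move $\mu$ to the nearest points of a finite rational net for $K$, obtaining $\mu'$, and put $s':=\int m\,d\mu'$. If the net is fine enough in terms of $\tau$, then $s'':=s+\frac{1-\tau}{\tau}(s-s')\in\mathcal K'$. We decompose $s''$ by the first part, with a set $V$ containing the net, and use $s=(1-\tau)s'+\tau s''$. The resulting atomic measure differs from $\mu'$ by $O(\tau)$ in total variation, with a constant depending only on $\mathcal K'$. Choosing first $\tau$ and then the net gives \eqref{atomic}.
\end{proof}

\subsection{Warm states}
Let $\kappa>0$. For a Lorentzian metric $g$ on $\R^4$, a future unit vector $u$, a density $\rho>0$ and a pressure $p\ge0$ we define
\begin{equation}\label{warm}
m^g_p(\rho,u):=\Big((\rho+4p)\,u\otimes u+p\,g^{-1},\ \ \Big(\rho+\frac{3p}2-\frac{\kappa p^2}{\rho+\kappa p}\Big)u\Big).
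\end{equation}
We omit $g$ when $g=\eta$. These \emph{warm states} have the following properties.
\begin{itemize}
\item[(W1)] $m_p^g(\rho,u)=\rho\,m(u)+O(p)$, uniformly in $\rho$, for $(g,u)$ in a compact set.
\item[(W2)] The density and the velocity of $(T,N)=m^g_p(\rho,u)$ are recovered by
\begin{equation}\label{read}
\rho=-\tr_gT,\qquad u=N/\sqrt{-g(N,N)} .
\end{equation}
We use \eqref{read} to define the density and the velocity of any state with $N$ future timelike.
\item[(W3)] If $u$ and $u'$ lie in a plane $\Pi$, then $m_p^g(\rho',u')-m_p^g(\rho,u)\in\mathrm{Sym}^2\Pi\times\Pi$.
\end{itemize}

The next lemma writes a nearly warm state as a mixture of much colder ones with nearby velocities. Let $Z:=\{-2,\dots,2\}^3\setminus\{0\}$. Given $\bar w>0$, the symmetries of $Z$ allow us to define $R>0$ and $\kappa$ by
\begin{equation}\label{kappa}
\bar wR^2\sum_{\zeta\in Z}\zeta\otimes\zeta=\tfrac14\,\mathrm{Id},\qquad \kappa:=2\bar wR^4\sum_{\zeta\in Z}|\zeta|^4 .
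\end{equation}

\begin{lemma}\label{l:small}
With the choice \eqref{kappa} there is $c_*>0$ with the following property. Let $\rho,p>0$, $p'\geq0$ and $s=(T,N)$ satisfy
\[
-\tr T=\rho,\qquad p\le c_*\rho,\qquad |s-m_p(\rho,e_0)|+p'\le c_*\,p^2/\rho .
\]
Then, with $a:=(p/\rho)^{1/2}$, there are weights $0\le w_\zeta\le2\bar w$ such that
\[
s=m_{p'}(\rho,e_0)+\sum_{\zeta\in Z}w_\zeta\Big(m_{p'}\big(\rho,v(aR\zeta)\big)-m_{p'}(\rho,e_0)\Big).
\]
\end{lemma}

\begin{proof}
The isomorphism $D:=(\rho^{-1}a^{-i}\mathsf M_i)_{i=0}^4$ has norm $O(\rho/p^2)$. From \eqref{warm} we compute
\[
\mathsf M\big(m_p(\rho,e_0)\big)=\Big(\rho+\frac{3p}2-\frac{\kappa p^2}{2(\rho+\kappa p)},\ 0,\ \frac p4\,\mathrm{Id},\ 0,\ \frac{\kappa p^2}{2(\rho+\kappa p)}\Big).
\]
Put $\bar w_\zeta:=\bar w$ for $\zeta\in Z$ and $\bar w_0:=1-\sum_Z\bar w_\zeta$. By \eqref{kappa},
\[
Ds=\big(1,0,\tfrac14\mathrm{Id},0,\tfrac\kappa2\big)+O(c_*)=\sum_{\zeta\in Z\cup\{0\}}\bar w_\zeta\,\mathsf P(R\zeta)+O(c_*).
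\]
By \eqref{stereo} and (W1),
\[
D\,m_{p'}\big(\rho,v(aR\zeta)\big)=\mathsf P(R\zeta)+O(c_*),\qquad\zeta\in Z\cup\{0\}.
\]
A polynomial of degree at most $4$ which vanishes on a $5\times5\times5$ grid is zero, so the vectors $\mathsf P(R\zeta)$ span $\R^{14}$. Thus $(*)$ gives $s=\sum_{Z\cup\{0\}}w_\zeta\,m_{p'}(\rho,v(aR\zeta))$ with $w_\zeta=\bar w_\zeta+O(c_*)$. Taking the trace of the first component we find $\sum w_\zeta=1$, and the claim follows for small $c_*$.
\end{proof}

\section{The main inductive proposition and proof of Theorem \ref{t:general}}

From now on $(M,\bar g)$ is smooth. Distances and balls refer to the Riemannian metric for which $e_0,\dots,e_3$ is orthonormal. Since $M$ need not be compact, constants and parameters are functions on $M$, and inequalities are pointwise. A function is \emph{sufficiently small} if it lies below a suitable positive continuous function. We note that
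\begin{equation}\label{majorant}
\text{every continuous function has a smooth majorant $L\ge1$ with $|\nabla\log L|\le L/2$.}
\end{equation}
Indeed, one can take $1/L=\sum c_i\psi_i$, for a locally finite partition of unity with compact supports and small constants $c_i>0$.

\subsection{Inductive proposition}
The objects of the iteration are a smooth metric $g$ close to $\bar g$ and a smooth $3$-form $J$. Their state is
\[
s(g,J):=(T(g),N),\qquad\text{where }\ \iota_N\vol_g=J .
\]
For a future $g$-unit vector $u$, we denote by $E_0=u,E_1,E_2,E_3$ the $g$-orthonormal frame obtained from $u,e_1,e_2,e_3$ by the Gram--Schmidt process. It depends smoothly on $(g,u)$.

A \emph{system of directions} is a family $(O_k,\zeta_k)$, where $\zeta_k\in\Z^3\setminus\{0\}$ and the $O_k\subset M$ form a locally finite family of closed sets, each of which meets only finitely many of the others.

\begin{proposition}\label{p:main}
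For every system of directions there are numbers $w_k^*>0$ with the following property. Given $\kappa>0$ and a continuous $A\ge1$, there are positive continuous functions $\eps_*$ and $C$ such that the following holds.

Let $\eps\le\eps_*$, $p\le1$, $\delta\le1$ and $L\ge1$ be smooth positive functions with
\begin{equation}\label{slow}
|\nabla\log\eps|+|\nabla\log p|+|\nabla\log\delta|+|\nabla\log L|\le L .
\end{equation}
Let $g$, $J$, a function $\rho$ and a future $g$-unit field $u$ be smooth and satisfy
\begin{gather}
|g-\bar g|_1\le\tfrac1{10},\qquad |g|_3+|J|_1\le L,\label{h1}\\
A^{-1}\le\rho\le A,\qquad |u|\le A,\qquad|\nabla\rho|+|\nabla u|\le AL.\label{h2}
\end{gather}
Assume that at each point $x$
\begin{equation}\label{mix}
s(g,J)=m^g_p(\rho,u)+\sum_{k:\,x\in O_k}w_k\big(m^g_p(\rho_k,u_k)-m^g_p(\rho,u)\big),
\end{equation}
where
\begin{equation}\label{h3}
u_k=\cosh t_k\,E_0+\sinh t_k\,\frac{\zeta_k^a}{|\zeta_k|}E_a,\qquad 0\le w_k\le w_k^*,\qquad\rho_k\ge A^{-1},\qquad|\rho_k-\rho|+|t_k|\le A\delta .
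\end{equation}
No regularity in $x$ is required of $w_k,\rho_k,t_k$. Then there are a smooth symmetric tensor $h$ and a smooth $2$-form $H$ with
\begin{equation}\label{c1}
|h|_1+|H|\le\eps,\qquad |h|_2+|H|_1\le C\delta\eps^{-1/60},\qquad|h|_3+|H|_2\le CL\eps^{-10},
\end{equation}
such that the state $s':=s(g+h,J+dH)$, its density $\rho'$ and its velocity $u'$ satisfy
\begin{equation}\label{c2}
|s'-m_p^{g+h}(\rho',u')|\le C\eps,\qquad|\rho'-\rho|+|u'-u|\le C(\delta+\eps),\qquad\rho'\ge(2A)^{-1}.
\end{equation}
Furthermore, let $\nu_x$ be the measure on $\R^4$ given by
\[
\int\phi\,d\nu_x:=\rho\phi(u)+\sum_kw_k\big(\rho_k\phi(u_k)-\rho\phi(u)\big).
\]
There are points $x_j$ and a partition of unity $\chi_j$, with $\chi_j$ supported in $B(x_j,\eps(x_j))$, such that for all $\varphi\in C^1_c(M\times\R^4)$
\begin{equation}\label{c3}
\Big|\int\rho'\varphi(x,u')\,dx-\sum_j\Big(\int\chi_j\,dx\Big)\int\varphi(x_j,\cdot)\,d\nu_{x_j}\Big|\le C_\varphi\sup_M\eps .
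\end{equation}
The number $C_\varphi$ depends only on $\varphi$, the spacetime, the system of directions, $\kappa$ and $A$.
\end{proposition}

It is important that $\eps_*$ and $C$ do not depend on $p$ or on $L$, hence not on the curvature of $g$. We prove the proposition in Section \ref{s:scheme}.

\subsection{Proof of Theorem \ref{t:general}}
Let $w^*_\zeta$ be the numbers associated with the finite system $(M,\zeta)_{\zeta\in Z}$. We set $\bar w:=\frac12\min_Z w_\zeta^*$ and fix $R$ and $\kappa$ by \eqref{kappa}. We apply Proposition \ref{p:main} once with $\delta=1$, to reach a nearly warm state, and then infinitely many times to remove the pressure.

\emph{Step 1: the first approximation.} Take a locally finite cover of $M$ by compact sets $Q_i$, and let $V_i$ and $c_i$ be given by Lemma \ref{l:large} for $\bar s(Q_i)$. If $f$ is given, we also require \eqref{atomic} for the measures $f(x,v)\,dv$, $x\in Q_i$, with a number $\sigma'$ chosen in Step 4. For $k=(i,v)$ with $v=v(z)\in V_i$, let $O_k:=Q_i$ and let $\zeta_k\in\Z^3$ be a positive multiple of $z$. This is a system of directions. Choose constants $\hat\rho_i\geq1$ with $2/(c_i\hat\rho_i)\le w^*_{(i,v)}$ for all $v\in V_i$.

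For each $x$ select one $i$ with $x\in Q_i$, and write $\bar s(x)=\sum_{V_i}c_vm(v)$. Let $\hat\rho\le 1$ be a sufficiently small smooth positive function and let $0<p_0\le\hat\rho$. By (W1) and $(*)$ there are coefficients $c_v'=c_v+O(\hat\rho)$, with a constant depending only on the data chosen for $Q_i$, such that
\[
\bar s(x)-m_{p_0}(\hat\rho,e_0)=\sum_{v\in V_i}\frac{c'_v}{\hat\rho_i}\big(m_{p_0}(\hat\rho_i,v)-m_{p_0}(\hat\rho,e_0)\big).
\]
We fix $\hat\rho$ so small that $0\le c_v'\le2/c_i$. This is then a decomposition \eqref{mix} for $(\bar g,\bar J,\hat\rho,e_0)$, in which the weights with a different index $i$ are zero. If $f$ is given, by decreasing $\hat\rho$ we also have
\begin{equation}\label{nuf}
\Big|\int\phi\,d\nu_x-\int\phi(v)f(x,v)\,dv\Big|\le2\sigma'\|\phi\|_{C^1}.
\end{equation}

Conditions \eqref{h2} and \eqref{h3} hold with $\delta=1$ and a function $A$ independent of $p_0$. Given a smooth $p_0$, we choose $\eps$ sufficiently small in terms of $p_0$, and then $L$ by \eqref{majorant} so that \eqref{slow} and \eqref{h1} hold. Proposition \ref{p:main} gives $g_0$ and $J_0=\bar J+dH_0$, with density $\rho_0$ and velocity $u_0$, such that
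\begin{gather}
|g_0-\bar g|_1+|H_0|\le p_0,\qquad|s(g_0,J_0)-m^{g_0}_{p_0}(\rho_0,u_0)|\le p_0^3,\label{start}\\
A_0^{-1}\le\rho_0\le A_0,\qquad|u_0|\le A_0 .\label{A0}
\end{gather}
The continuous function $A_0\ge1$ does not depend on $p_0$, $\eps$ or $L$. We may therefore take $p_0$ sufficiently small in terms of $A_0$ and $\omega$.

\emph{Step 2: the iteration.} By \eqref{majorant} there is a smooth $L_*\ge1+|g_0|_3+|J_0|_1+|\nabla\log p_0|$ with $|\nabla\log L_*|\le L_*$. Set
\[
p_q:=p_0^{3^q},\qquad L_q:=L_*\,p_q^{-51}.
\]
We construct $g_q$ and $J_q=\bar J+dH_q$, with density $\rho_q$ and velocity $u_q$, such that
\begin{align}
|g_q-\bar g|_1+|H_q|&\le p_0+\textstyle\sum_{i<q}p_i^{10},\label{i1}\\
|g_q|_3+|J_q|_1&\le L_q,\label{i2}\\
|s(g_q,J_q)-m^{g_q}_{p_q}(\rho_q,u_q)|&\le p_q^3,\label{i3}\\
|\rho_q-\rho_0|+|u_q-u_0|&\le\textstyle\sum_{i<q}p_i^{1/3}.\label{i4}
\end{align}
These estimates hold for $q=0$. Assume them for some $q$. In this step $\lesssim$ hides a continuous function which depends on $A_0$, but not on $q$, $p_0$ or $L_*$.

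For $p_0$ sufficiently small, \eqref{i1}, \eqref{i4} and \eqref{A0} give
\begin{equation}\label{unif}
|g_q-\bar g|_1+|H_q|\le\min\{\omega,\tfrac1{10}\},\qquad(2A_0)^{-1}\le\rho_q\le2A_0,\qquad|u_q|\le2A_0 .
\end{equation}
The tensor $T(g)$ is linear in $\nabla^2g$, with coefficients depending smoothly on $g$, up to a smooth function of $(x,g,\nabla g)$. Hence $|\nabla s(g_q,J_q)|\lesssim L_q$. By \eqref{read} and \eqref{i3}, also $|\nabla\rho_q|+|\nabla u_q|\lesssim L_q$.

At each point we apply Lemma \ref{l:small} in the frame $E$ of $(g_q,u_q)$, with $p=p_q$ and $p'=p_{q+1}=p_q^3$. Its hypotheses follow from \eqref{i3} if $p_0$ is sufficiently small. We obtain a decomposition \eqref{mix} for the system $(M,\zeta)_{\zeta\in Z}$ and the pressure $p_{q+1}$, with $\rho_\zeta=\rho_q$ and $|t_\zeta|\lesssim p_q^{1/2}$. We now take
\[
\eps=p_q^{10},\qquad p=p_{q+1},\qquad\delta=p_q^{1/2},\qquad L=L_q .
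\]
The left hand side of \eqref{slow} is at most $66\cdot3^qL_*$, which is smaller than $L_q$ when $p_0\le\frac12$. So Proposition \ref{p:main} applies, with a function $A$ determined by $A_0$. Let $g_{q+1}:=g_q+h$ and $H_{q+1}:=H_q+H$. Then \eqref{i1} holds for $q+1$, and
\begin{align}
|g_{q+1}-g_q|_2+|H_{q+1}-H_q|_1&\lesssim p_q^{1/3},\label{inc2}\\
|g_{q+1}-g_q|_3+|H_{q+1}-H_q|_2&\lesssim L_*\,p_q^{-151}.\label{inc3}
\end{align}
Since $L_{q+1}=L_*p_q^{-153}$, we get \eqref{i2}. By \eqref{c2}, the left hand side of \eqref{i3} at step $q+1$ is $\lesssim p_q^{10}=p_q\,p_{q+1}^3$, and $|\rho_{q+1}-\rho_q|+|u_{q+1}-u_q|\lesssim p_q^{1/2}$. This gives \eqref{i3} and \eqref{i4}. In each case a positive power of $p_q\le p_0$ absorbs the implicit function, so a single choice of $p_0$ works for all $q$.

\emph{Step 3: convergence.} Fix $x_0\in M$ and put $P_q:=p_q(x_0)$. In a small coordinate ball around $x_0$ we have $P_0^{1.01}\le p_0\le P_0^{0.99}$, and hence $P_q^{1.01}\le p_q\le P_q^{0.99}$ for all $q$. Interpolating between \eqref{inc2} and \eqref{inc3} in this ball, we find
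\[
\|g_{q+1}-g_q\|_{C^{2,\alpha}}+\|H_{q+1}-H_q\|_{C^{1,\alpha}}\le C\,P_q^{\,0.33(1-\alpha)-153\alpha}\le C\,P_q^{1/50},
\]
with $C$ independent of $q$. Thus $g_q\to g$ in $C^{2,\alpha}_\loc$ and $H_q\to H$ in $C^{1,\alpha}_\loc$. By \eqref{read}, $(\rho_q,u_q)\to(\rho,u)$ in $C^\alpha_\loc$. From \eqref{i3} and (W1) we conclude that $s(g,\bar J+dH)=\rho\,m(u)$. This is \eqref{dust} together with the identity in \eqref{general}. The remaining bounds follow from \eqref{unif}.

\emph{Step 4: the test functions.} We may assume $\|\varphi_i\|_{C^1}\le1$. Let $K\subset M$ be a compact neighbourhood of the projections of their supports, and choose $\sigma'$ in Step 1 so that $2\sigma'\vol_{\bar g}(K)\le\sigma/3$. By \eqref{i4}, for $p_0$ sufficiently small,
\[
\Big|\int\rho\,\varphi_i(x,u)\,dx-\int\rho_0\,\varphi_i(x,u_0)\,dx\Big|\le\sigma/3 .
\]
The function $\int\varphi_if\,dv$ is continuous with compact support. Hence \eqref{c3} and \eqref{nuf} show that $\int\rho_0\varphi_i(x,u_0)\,dx$ is within $2\sigma/3$ of $\iint\varphi_if$, provided that $\sup\eps$ is small enough in Step 1. This proves \eqref{tests}. \qed

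\section{The convex integration scheme and proof of the inductive proposition}\label{s:scheme}

In this section $\lesssim$ and $O(\cdot)$ hide a continuous function which depends only on the spacetime, the system of directions, $\kappa$ and $A$. We fix a locally finite atlas of relatively compact charts, each of which extends to a neighbourhood of its closure. We take $\eps_*$ so small that every ball $B(x,20\eps_*(x))$ has the following properties: it is relatively compact in one of the charts; the volumes of the balls inside it are within a factor $2$ of the Euclidean ones; and any two sets $O_k$ which meet it intersect each other. The last property can be arranged because each point has a neighbourhood which meets only the $O_k$ containing that point. By local finiteness, it does not matter at which point of such a ball an implicit function is evaluated. We will decrease $\eps_*$ finitely many more times.

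\subsection{Localization step}
We define the size of the cells and the frequency by
\begin{equation}\label{scales}
\ell:=\frac{\eps^4}L,\qquad\lambda:=\frac L{\eps^7},\qquad\text{so that }\ \lambda\ell=\eps^{-3}.
\end{equation}
By \eqref{slow} the function $1/L$ is $1$-Lipschitz. It follows that on $B(x,20\ell(x))$ first $L$, and then $\eps$, $\delta$, $\ell$ and $\lambda$, agree with their values at $x$ up to a factor $1+O(\eps^4)$. Write $s:=s(g,J)$. By \eqref{slow}--\eqref{h2} the gradients of $g,p,\rho,u,E$ and $s$ are $O(L)$. Therefore
\begin{equation}\label{frozen}
g,\ p,\ \rho,\ u,\ E,\ s\quad\text{vary by $O(\eps^4)$ on } B(x,20\ell(x)).
\end{equation}
Note also that $|s|\lesssim1$ by \eqref{mix}.

Choose a maximal family of pairwise disjoint balls $B(x_j,\ell(x_j)/4)$. From now on a subscript $j$ denotes the value at $x_j$, and $w_{jk},\rho_{jk},t_{jk}$ are the data of \eqref{mix} at $x_j$. The balls $B(x_j,\ell_j)$ cover $M$, and the \emph{cells} $B_j:=B(x_j,2\ell_j)$ form a locally finite family. Comparing volumes, each cell meets at most $n_*$ cells, where $n_*$ is an absolute constant. There is thus a smooth partition of unity with
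\[
\chi_j\in C_c^\infty(B_j),\qquad0\le\chi_j\le1,\qquad|\nabla^n\chi_j|\lesssim\ell^{-n}\quad(n\le3).
\]

By an affine change of the coordinates of a chart containing $B(x_j,20\ell_j)$, we obtain coordinates $X_j=(X_j^0,\vec X_j)$ whose coordinate vectors at $x_j$ are $E_0,\dots,E_3$. The linear part of this change and its inverse are $O(1)$. In these coordinates $g=\eta+O(\ell)$ on $B_j$.

If $B_i\cap B_j\ne\emptyset$, then \eqref{frozen} shows that $\lambda_i\,d\vec X_i-\lambda_j\,d\vec X_j=O(\lambda\eps^4)$ on $B_j$. Since $\lambda\ell\eps^4=\eps$, there is a constant vector $\beta_{ij}\in\R^3$ with
\begin{equation}\label{lattice}
\lambda_i\vec X_i=\lambda_j\vec X_j+\beta_{ij}+O(\eps)\qquad\text{on }B_j .
\end{equation}

\subsection{Separation of the tubes}
Let $\T^3=\R^3/\Z^3$ and let $\Gamma_k\subset\T^3$ be the closed subgroup which is the image of $\R\zeta_k$. Each $\Gamma_k+\Gamma_{k'}$ is a subtorus of dimension at most $2$, so the measure of its $r$-neighbourhood tends to zero with $r$. We can therefore choose radii $r_k>0$ such that, for every $k$,
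\begin{equation}\label{radii}
n_*\sum_{k':\,O_{k'}\cap O_k\ne\emptyset}\big|\{y\in\T^3:\dist(y,\Gamma_k+\Gamma_{k'})\le2r_k+2r_{k'}\}\big|<1 .
\end{equation}
Here we use that each sum is finite and that each radius appears in finitely many sums. We also take $r_k$ so small that $\dist(\cdot,\Gamma_k)^2$ is smooth where it is less than $4r_k^2$, and that for a constant $a_k>0$
\begin{equation}\label{area}
\big|\{\dist(\cdot,\Gamma_k)^2<\tau\}\big|=a_k\tau\qquad\text{for }0\le\tau\le r_k^2 .
\end{equation}
We define $w_k^*:=a_kr_k^2$. These numbers depend only on the system of directions.

Below, $(j,k)$ ranges over the pairs with $x_j\in O_k$.

\begin{lemma}\label{l:disjoint}
There are shifts $b_{jk}\in\T^3$ such that the sets
\[
S_{jk}:=\{x\in B_j:\ \dist(\lambda_j\vec X_j(x)-b_{jk},\Gamma_k)<r_k\}
\]
are pairwise disjoint.
\end{lemma}

\begin{proof}
We enumerate the pairs and choose the shifts one after the other. Suppose that $S_{jk}$ meets $S_{ik'}$ for an earlier pair $(i,k')$. Then $B_i$ meets $B_j$, and so $O_{k'}$ meets $O_k$. For $\eps_*$ sufficiently small the error in \eqref{lattice} is less than $r_{k'}$, whence
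\[
\dist\big(b_{jk}+\beta_{ij}-b_{ik'},\,\Gamma_k+\Gamma_{k'}\big)\le r_k+2r_{k'} .
\]
For each $k'$ there are at most $n_*$ possible indices $i$. By \eqref{radii}, the values of $b_{jk}$ for which one of these inequalities holds do not cover $\T^3$. We pick any other value.
\end{proof}

\subsection{Perturbation step}
Fix a pair $(j,k)$ and work in the coordinates $X_j$, raising and lowering indices with $\eta$. For a function $F(x,y)$ on $B_j\times\T^3$, we denote by $\langle F\rangle$ its mean in $y$, and we set $F^\sharp(x):=F(x,\lambda_j\vec X_j(x))$.

Let $\Theta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The profile of the tube is
\[
\theta_{jk}(x,y):=\Theta\Big(\frac{\chi_j(x)w_{jk}/a_k-\dist(y-b_{jk},\Gamma_k)^2}{\eps_j}\Big).
\]
Since $w_{jk}\le w_k^*$, this function is smooth and $\theta^\sharp_{jk}$ vanishes outside $S_{jk}$. By \eqref{area}, for every bounded continuous $\Phi$ with $\Phi(0)=0$,
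\begin{equation}\label{mean}
\langle\Phi(\theta_{jk})\rangle=\chi_jw_{jk}\,\Phi(1)+O\big(\eps\sup|\Phi|\big).
\end{equation}

For $\tau\in[0,1]$ let
\begin{gather*}
\rho_{jk}(\tau):=\rho_j+\tau(\rho_{jk}-\rho_j),\qquad u_{jk}(\tau):=\Big(\cosh(\tau t_{jk}),\ \sinh(\tau t_{jk})\frac{\zeta_k}{|\zeta_k|}\Big),\\
\gamma_{jk}(\tau):=m^\eta_{p_j}\big(\rho_{jk}(\tau),u_{jk}(\tau)\big).
\end{gather*}
We regard $\gamma_{jk}(\tau)$ as a pair of tensor fields on $B_j$ with constant components in the coordinates $X_j$. By \eqref{h3}, its derivatives in $\tau$ of orders $1,2,3$ are $O(\delta)$. Define $F_{jk}$ and $U_{jk}$ by
\begin{equation}\label{poisson}
F_{jk}:=\gamma_{jk}(\theta_{jk})-\gamma_{jk}(0),\qquad\Delta_yU_{jk}=F_{jk}-\langle F_{jk}\rangle,\qquad\langle U_{jk}\rangle=0 .
\end{equation}
Both vanish where $\chi_j=0$. We drop the indices and write $U=(U^{\mu\nu},U^\mu)$.

By (W3), $F$ and $U$ take values in $\mathrm{Sym}^2\Pi\times\Pi$, where $\Pi$ is spanned by $(1,0)$ and $(0,\zeta_k)$. Moreover $\zeta_k\cdot\nabla_yU=0$. With the convention $\partial_{y^0}=0$, these two facts give
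\begin{equation}\label{divfree}
\partial_{y^\mu}U^{\mu\nu}=0,\qquad\partial_{y^\mu}U^\mu=0 .
\end{equation}
The operator $\Delta_y^{-1}$ is bounded on $L^\infty(\T^3)$ and commutes with derivatives, so
\begin{equation}\label{Ucrude}
|\partial_X^n\partial_y^{n'}F|+|\partial_X^n\partial_y^{n'}U|\lesssim\delta\,\ell^{-n}\eps^{-n-n'},\qquad n+n'\le3 .
\end{equation}
By interpolation $\|F\|_{C_y^{1/60}}\lesssim\delta\eps^{-1/60}$, and the Schauder estimate yields
\begin{equation}\label{Ufine}
|\partial_y^2U|\lesssim\delta\eps^{-1/60}.
\end{equation}

We can now define the perturbations. Let
\begin{gather*}
\bar h^{\mu\nu}:=-2\lambda_j^{-2}(U^{\mu\nu})^\sharp,\qquad(h_{jk})_{\mu\nu}:=\bar h_{\mu\nu}-\tfrac12\eta_{\mu\nu}\tr_\eta\bar h,\\
K^{\mu\nu}:=\lambda_j^{-1}\big(\partial_{y^\nu}U^\mu-\partial_{y^\mu}U^\nu\big)^\sharp .
\end{gather*}
Let $H_{jk}$ be the $2$-form dual to the antisymmetric tensor $K$, normalized so that
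\[
dH_{jk}=\iota_{Y_{jk}}\big(dX_j^0\wedge\dots\wedge dX_j^3\big),\qquad Y_{jk}^\mu:=\partial_\nu K^{\mu\nu}.
\]
Both $h_{jk}$ and $H_{jk}$ are smooth and compactly supported in $B_j$. We set
\[
h:=\sum_{j,k}h_{jk},\qquad H:=\sum_{j,k}H_{jk}.
\]
At each point these sums have $O(1)$ nonzero terms.

A derivative falling on the slow variable $x$ instead of the fast variable $y$ gains a factor $(\lambda\ell)^{-1}=\eps^3$. Thus \eqref{Ucrude} gives
\begin{equation}\label{sizes}
|h_{jk}|\lesssim\delta\lambda^{-2},\qquad|h_{jk}|_1+|H_{jk}|\lesssim\delta\lambda^{-1}\eps^{-1}\le\delta\eps^6,\qquad|h_{jk}|_3+|H_{jk}|_2\lesssim\lambda\eps^{-3}=L\eps^{-10},
\end{equation}
and also
\begin{equation}\label{fast}
\lambda_j^{-2}\partial_\mu\partial_\nu(U^\sharp)=(\partial_{y^\mu}\partial_{y^\nu}U)^\sharp+O(\delta\eps),\qquad
\lambda_j^{-1}\partial_\mu\big((\partial_{y^\nu}U)^\sharp\big)=(\partial_{y^\mu}\partial_{y^\nu}U)^\sharp+O(\delta\eps).
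\end{equation}
By \eqref{Ufine} and \eqref{fast} we have $|h_{jk}|_2+|H_{jk}|_1\lesssim\delta\eps^{-1/60}$. For $\eps_*$ sufficiently small this proves \eqref{c1}.

\subsection{The new state and conclusions}

\begin{lemma}\label{l:state}
We have
\begin{equation}\label{newstate}
s'=s+\sum_{j,k}\big(F_{jk}^\sharp-\langle F_{jk}\rangle\big)+O(\eps).
\end{equation}
\end{lemma}

\begin{proof}
Write $T(g)=\mathbf a(g)\nabla^2g+\mathbf b(x,g,\nabla g)$ with $\mathbf a$ and $\mathbf b$ smooth. By \eqref{h1} and \eqref{sizes},
\[
T(g+h)-T(g)=\mathbf a(g+h)\nabla^2h+O\big(|h|\,L+|h|_1\big)=\sum_{j,k}\mathbf a(g+h)\nabla^2h_{jk}+O(\eps).
\]
On $B_j$ we have $g+h=\eta+O(\eps^4)$ in the coordinates $X_j$. Hence, up to an error $O(\eps^4|h_{jk}|_2+|h_{jk}|_1)=O(\eps)$, the term $\mathbf a(g+h)\nabla^2h_{jk}$ is the linearization at $\eta$ of the Einstein tensor, applied to $h_{jk}$. This linearization is
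\[
-\tfrac12\,\partial^\beta\partial_\beta\bar h^{\mu\nu}+\tfrac12\,\partial^\mu\partial_\beta\bar h^{\beta\nu}+\tfrac12\,\partial^\nu\partial_\beta\bar h^{\beta\mu}-\tfrac12\,\eta^{\mu\nu}\partial_\beta\partial_{\beta'}\bar h^{\beta\beta'} .
\]
By \eqref{fast} and \eqref{divfree} the last three terms are $O(\eps)$, while the first one is $(\Delta_yU^{\mu\nu})^\sharp+O(\eps)$. In view of \eqref{poisson}, this is the first component of \eqref{newstate}.

As for the second component, on $B_j$ the forms $\vol_{g+h}$, $\vol_g$ and $dX_j^0\wedge\dots\wedge dX_j^3$ agree up to factors $1+O(\eps^4)$. Since $|N|\lesssim1$ and $|Y_{jk}|\lesssim\eps^{-1}$, the new current is $N+\sum Y_{jk}+O(\eps)$. Again by \eqref{fast} and \eqref{divfree}, $Y^\mu_{jk}=(\Delta_yU^\mu)^\sharp+O(\eps)$.
\end{proof}

We now compute the mean terms in \eqref{newstate}. By \eqref{mean}, the decomposition \eqref{mix} at $x_j$, and \eqref{frozen},
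\[
\sum_k\langle F_{jk}\rangle=\chi_j\sum_kw_{jk}\big(\gamma_{jk}(1)-\gamma_{jk}(0)\big)+O(\eps)=\chi_j\big(s-m_p^g(\rho,u)\big)+O(\eps)\qquad\text{on }B_j.
\]
Summing over $j$, we obtain
\begin{equation}\label{final}
s'=m_p^g(\rho,u)+\sum_{j,k}F_{jk}^\sharp+O(\eps).
\end{equation}
By Lemma \ref{l:disjoint}, at most one term of the sum is nonzero at each point. Outside the sets $S_{jk}$ we thus have $s'=m^g_p(\rho,u)+O(\eps)$. On $S_{jk}$ we have $m^g_p(\rho,u)=\gamma_{jk}(0)+O(\eps)$, and so
\[
s'=\gamma_{jk}(\theta_{jk}^\sharp)+O(\eps).
\]
In both cases $s'$ is within $O(\eps)$ of a warm state whose density lies in $[A^{-1},2A]$, whose velocity is $O(1)$, and whose metric and pressure are within $O(\eps)$ of $g+h$ and $p$. The maps \eqref{warm} and \eqref{read} are smooth near these states. Hence, for $\eps_*$ sufficiently small, $\rho'$ and $u'$ are well defined and smooth, and
\begin{equation}\label{values}
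(\rho',u')=O(\eps)+\begin{cases}\big(\rho_{jk}(\theta^\sharp_{jk}),\,u_{jk}(\theta^\sharp_{jk})\big)&\text{on }S_{jk},\\[2pt](\rho,u)&\text{outside }\bigcup S_{jk}.\end{cases}
\end{equation}
Here and below $u_{jk}(\tau)$ stands for its components in the frame $e$ at $x_j$. The three estimates in \eqref{c2} follow.

It remains to prove \eqref{c3}. We now allow the implicit constants to depend on $\varphi$, and we set
\[
\Phi_{jk}(\tau):=\rho_{jk}(\tau)\,\varphi\big(x_j,u_{jk}(\tau)\big)-\rho_j\,\varphi(x_j,u_j).
\]
Only the cells which meet the projection of the support of $\varphi$ play a role, and they lie in a fixed compact set. By \eqref{values} and \eqref{frozen},
\begin{equation}\label{testsum}
\rho'\varphi(x,u')=\sum_j\chi_j\,\rho_j\,\varphi(x_j,u_j)+\sum_{j,k}\Phi_{jk}(\theta_{jk})^\sharp+O(\eps).
\end{equation}
The function $\Phi_{jk}(\theta_{jk})$ is Lipschitz in $x$ with constant $O(\ell^{-1}\eps^{-1})$, and it vanishes where $\chi_j=0$. We cover $B_j$ by coordinate cubes of side $\lambda_j^{-1}$, on each of which $y$ runs over one period, and we freeze $x$ and the volume density in each cube. Since $(\lambda\ell\eps)^{-1}=\eps^2$, we get
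\[
\int\Phi_{jk}(\theta_{jk})^\sharp\,dx=\int\langle\Phi_{jk}(\theta_{jk})\rangle\,dx+O(\eps_j^2\ell_j^4)=w_{jk}\Phi_{jk}(1)\int\chi_j\,dx+O(\eps_j\ell_j^4),
\]
where the second equality is \eqref{mean}. The sum of the $\ell_j^4$ over the relevant cells is bounded. Integrating \eqref{testsum} therefore gives \eqref{c3}, and the proof of Proposition \ref{p:main} is complete. \qed

\appendix

\section{Rigidity above the exponent \texorpdfstring{$1/3$}{1/3}}\label{s:rigid}

The following is an application of the commutator argument of Constantin, E and Titi \cite{CET}. We denote by $\mathcal X_g=v^\mu\partial_{x^\mu}-\Gamma^\mu_{\nu\nu'}v^\nu v^{\nu'}\partial_{v^\mu}$ the geodesic spray.

\begin{proposition}\label{p:rigid}
Let $(g,\rho,u)$ be a classical solution of \eqref{dust} with $\rho>0$ and $\rho,u\in C^\beta_\loc$, $\beta>\frac13$. Then
\[
\int_M\rho\,(\mathcal X_g\varphi)(x,u)\,\vol_g=0\qquad\text{for all }\varphi\in C_c^\infty(TM).
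\]
\end{proposition}

\begin{proof}
We may assume that $\beta<1$ and that $\varphi$ is supported over one chart. Let $W=\sqrt\rho\,u$ be any future timelike $C^1$ field, and put $Y:=\dv_g(W\otimes W)$. Then $\dv_g(\rho u)=-g(Y,u)$, and $\rho$ times the acceleration of $u$ equals $Y+g(Y,u)u$. Consequently
\begin{equation}\label{companion}
\dv_g\big(\rho\,\varphi(x,u)\,u\big)=\rho\,(\mathcal X_g\varphi)(x,u)+\Psi(x,W)\cdot Y,
\end{equation}
where $\Psi(x,W)\cdot Y:=-\varphi\,g(Y,u)+\partial_v\varphi\cdot(Y+g(Y,u)u)$. The function $\Psi$ is $C^1$.

Now let $W=\sqrt\rho\,u$ come from the solution, and let $W_\tau$ be its mollification at scale $\tau$. The Bianchi identity holds for $C^2$ metrics in the sense of distributions, by approximation. Hence, locally uniformly,
\[
\dv_g(W_\tau\otimes W_\tau)^\nu=\partial_\mu\big(W^\mu_\tau W^\nu_\tau-(W^\mu W^\nu)_\tau\big)+o(1).
\]
The commutator in parentheses is $O(\tau^{2\beta})$, while $\partial\big(\Psi(x,W_\tau)\big)=O(\tau^{\beta-1})$. We integrate \eqref{companion} for $W_\tau$. After an integration by parts the last term contributes $O(\tau^{3\beta-1})+o(1)$, and we let $\tau\to0$.
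\end{proof}

If such solutions converge as in Theorem \ref{t:vlasov}(c), the limit $f$ solves the Vlasov equation. The function \eqref{example} does not solve it, because $v^0$ is constant along the geodesics of $\R\times S^3$. Thus $\alpha$ cannot be replaced in Theorem \ref{t:vlasov} by an exponent larger than $\frac13$.

\end{document}
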